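\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Strongly Polynomial Min-Cost Flow in Nearly-Linear Time\\ on Bounded Treewidth Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic, strongly polynomial algorithm for min-cost flow that uses $\Ot(m\tau^3+S)$ arithmetic operations on a graph with $m$ arcs and a tree decomposition of width $\tau$ and size $S$. Costs, capacities and demands may all be arbitrary real numbers. The known nearly-linear algorithms for these graphs slow down as the input numbers get longer. To our knowledge, the best strongly polynomial bound, even for treewidth three, was the $\Ot(m^2)$ bound that Orlin proved for general graphs in 1988.

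The main ingredient is an interior point method whose total work does not depend on the costs. It follows the central path of a quadratic model of the barrier exactly, and charges every update to the growth of the barrier itself. As a corollary, min-cost flow on a graph of treewidth $\tw$ takes $\Ot(m\cdot\tw^3)$ expected operations when no decomposition is supplied.
\end{abstract}

\tableofcontents

\section{Introduction}

Interior point methods (IPMs), combined with dynamic data structures, have brought min-cost flow with polynomially bounded integer data down to $m^{1+o(1)}$ time~\cite{CKLPPS}. On graphs with small separators they do better. Dong, Lee and Ye~\cite{DLY} solved linear programs of treewidth $\tau$ in time $\Ot(m\tau^2)$ times a logarithmic accuracy factor, and this was improved in~\cite{GS,DGLSY}. Planar min-cost flow was solved in nearly-linear time in~\cite{DGGLPSY}. Dong and Ye~\cite{DY} then solved min-cost flow in $\Ot(m\sqrt\tau\log M+S)$ expected time, given a tree decomposition of width $\tau$ and size $S$ and integer data of magnitude at most $M$.

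All these bounds grow with the length of the input numbers. This is inherent in the way the methods measure progress: they shrink the duality gap geometrically, and the gap may have to pass through $m$ unrelated orders of magnitude. An algorithm is \emph{strongly polynomial} if its number of additions, subtractions, multiplications, divisions and comparisons is bounded by a polynomial in the size of the graph alone, and if all its numbers have polynomial encoding length on rational input. Tardos~\cite{Tardos} gave the first such algorithm for min-cost flow. After an improvement by Galil and Tardos~\cite{GT}, Orlin~\cite{Orlin93} obtained $O(m\log n\,(m+n\log n))$ operations, which remains the best published bound.

Nearly-linear strongly polynomial algorithms for min-cost flow are known on a few classes of treewidth two, such as two-terminal series-parallel networks~\cite{BT} and outerplanar graphs~\cite{KN}. More is known when only one kind of data is present. Maximum flow takes linear time for constant treewidth~\cite{HKNR}, and Dadush, Orlin, Sidford and V\'egh~\cite{DOSV} recently gave an $m^{1+o(1)}\tau$ bound. Shortest paths with negative real lengths take $m^{1+o(1)}$ operations on all graphs~\cite{HLLZ}. When costs and capacities are both unrestricted, we know of no published subquadratic bound for treewidth three.

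We show that a nearly-linear number of operations suffices for every constant, and even polylogarithmic, treewidth.

\begin{theorem}[Main result]\label{thm:main}
Let $G$ be a connected directed graph with $m$ arcs, real costs, real demands, and capacities in $[0,\infty]$. Given a tree decomposition of $G$ of width $\tau$ and size $S$, a deterministic strongly polynomial algorithm finds a minimum-cost flow and optimal potentials, or reports that the instance is infeasible or unbounded, in $\Ot(m\tau^3+S)$ arithmetic operations.\footnote{The notation $\Ot(\cdot)$ hides powers of $\log m$ only. Treewidth refers to the underlying undirected graph, and we assume $\tau\ge1$.}
\end{theorem}

For example, a multi-period network with at most $p$ vertices per period, whose arcs join equal or consecutive periods, has treewidth below $2p$. It is solved in $\Ot(mp^3)$ operations, which is nearly linear in the number of periods. The decomposition also need not be part of the input.

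\begin{corollary}\label{cor:main}
Min-cost flow with real data on a connected graph $G$ with $m$ arcs can be solved in $\Ot(m\cdot\tw(G)^3)$ expected arithmetic operations, or deterministically in $\Ot(m\cdot\tw(G)^7)$.
\end{corollary}

The technical core is the following solver for real costs and small integer demands. A \emph{transshipment instance} is a min-cost flow instance in which every capacity is infinite.

\begin{theorem}[Cost-independent IPM]\label{thm:ipm}
Suppose a transshipment instance on a connected graph with $m$ arcs has real costs, integer demands $b$ with $\|b\|_1\le U$, and an optimal flow. Given a tree decomposition of width $\tau$ and size $S$, a deterministic algorithm finds a vector $x$ with $\|x-f\|_\infty\le1/10$ for some optimal flow $f$. It uses $(m\tau^2+S)\log^{O(1)}(mU)$ arithmetic operations, on numbers of polynomial encoding length.
\end{theorem}

Theorem~\ref{thm:main} improves on Orlin's bound when $\tau\le m^{1/3-\Omega(1)}$, so it gives nothing new for general graphs. On polynomially bounded integer data, the $\sqrt\tau$ dependence of~\cite{DY} remains better than ours. As usual for strongly polynomial algorithms, we count arithmetic operations and do not claim a nearly-linear number of bit operations.

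\section{Overview}

\paragraph{Removing the size of the demands.}
After subdividing arcs, capacities become demands. Following~\cite{GT,Orlin93}, we work in rounds. Each round rounds the largest remaining demands to small integers, solves the rounded instance, and contracts the arcs that carry much flow. There may be $\Omega(m)$ rounds, but the total number of vertices with nonzero rounded demand, which we call \emph{terminals}, is $O(m)$.

A round must therefore cost about as much as its number of terminals. We replace the graph by distance labels of the terminals, computed from a separator tree. A round with $k$ terminals then becomes an instance with $\Ot(k\tau)$ arcs and treewidth $\Ot(\tau)$. Compressing each round is the strategy of~\cite{Orlin13,DOSV} for maximum flow, where only reachability needs to be preserved. The distance tables and labels are classical~\cite{CZ,GPPR}.

\paragraph{Removing the size of the costs.}
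The compressed instance still has real costs, and it can have $\Omega(m)$ terminals. This is the main difficulty. Augmenting one path at a time does not obviously help, because each path can change the residual status of most arcs.

Our starting point is the Pythagorean inequality for Bregman divergences. Let $x^1$ and $x^2$ minimize $t\,c^\top x+\phi(x)$ over the feasible flows for parameters $0\le t_1<t_2$, where $\phi(x)=-\sum_e\ln x_e$. Then $c^\top x^2\le c^\top x^1$, and hence
\begin{equation}\label{eq:pyth}
\phi(x^2)-\phi(x^1)\;\ge\;\phi(x^2)-\phi(x^1)-\nabla\phi(x^1)^\top(x^2-x^1).
\end{equation}
For small moves, the right side is about half the squared relative distance between the two points. An arc with tiny flow is unused by every integral optimum, so it can be fixed, in the spirit of~\cite{Tardos}. Thus $\phi$ has range $O(m\log(mU))$. We choose each increase of $t$ to produce a move of fixed length, however large that increase has to be. (Passing straight parts of the central path in one step goes back to~\cite{VY}.) Then \eqref{eq:pyth} bounds the number of steps by $\Ot(m)$. Applied to dyadic intervals of steps, it also bounds the total number of significant coordinate changes by $\Ot(m)$.

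\paragraph{Keeping errors out of the count.}
Each step must now take time independent of $m$. As in robust IPMs~\cite{CLS,DLY,DGGLPSY}, we update coordinates lazily, on a dyadic schedule, inside a nested dissection. But an $\ell_\infty$ centrality error on all $m$ coordinates could add $\Ot(m)$ to the error in \eqref{eq:pyth} at every use. We therefore replace each term of the barrier by a quadratic and follow the central path of this model \emph{exactly}. Errors arise only when a quadratic is replaced. A replacement is caused by a relative move of size $\delta$, which earns about $\delta^2$ in \eqref{eq:pyth}, while its error is about $\delta^3$. So the replacements pay for themselves.

\section{A cost-independent interior point method}\label{sec:ipm}

A flow meets demands $b$ if inflow minus outflow equals $b_v$ at each vertex $v$. For potentials $y$ and an arc $e=(u,v)$, write $(\nabla y)_e=y_v-y_u$. In a transshipment instance, $y$ is \emph{feasible} if $\nabla y\le c$, and $e$ is \emph{tight} if $(\nabla y)_e=c_e$. The dual problem maximizes $b^\top y$ over feasible $y$. We use the standard \emph{conformal decomposition} of a vector on the arcs into weighted simple paths and cycles, each of which traverses an arc forward only where the vector is positive and backward only where it is negative.

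To \emph{subdivide} an arc $e=(u,v)$ of capacity $\kappa$, replace it by a new vertex $p$ of demand $\kappa$ and two uncapacitated arcs, $(u,p)$ of cost $c_e$ and $(v,p)$ of cost $0$, and lower the demand of $v$ by $\kappa$. Flow $f_e$ corresponds to flows $f_e$ and $\kappa-f_e$ on the new arcs.

\subsection{The starting point}

Consider an instance as in Theorem~\ref{thm:ipm}, with $U$ a positive integer. It has an acyclic optimal flow, whose values are at most $U$. Give every arc capacity $2U$ and initial flow $U$. Add a vertex $z$. For each vertex $v$ whose demand is now missed by $q_v>0$ in absolute value, add a suitably directed arc between $z$ and $v$ with capacity $2q_v$, initial flow $q_v$ and cost $1+\sum_e|c_e|$. No optimal flow uses a new arc: otherwise its difference from a flow avoiding $z$ would contain an improving cycle through $z$.

Now subdivide all arcs. The result is a transshipment instance with integer demands, $O(m)$ arcs, and a tree decomposition of width $O(\tau)$. Its optimal flows restrict to optimal flows of the original instance, and all its feasible flows are bounded by $O(mU)$. The initial flow $x^0$ is a positive integer vector. The vector $(1/x^0_e)_e$ is orthogonal to every circulation, because the two arcs entering a subdivision vertex have equal initial flow. From now on $m$ denotes the number of arcs of this instance.

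\subsection{The method}

For a sufficiently large constant $C$, set
\[
L=\lceil C\log_2(2mU)\rceil,\qquad \delta=2^{-12}L^{-5},\qquad \eps=4L\delta,\qquad\theta=\frac1{10m}.
\]
Each arc is \emph{live} or \emph{frozen}. The flow on a frozen arc never changes again. A live arc has an \emph{anchor} $a_e>0$ and a \emph{residual} $\xi_e$, which define its model barrier
\[
F_e(x_e)=-\ln a_e-r_e+\tfrac12r_e^2+\xi_er_e,\qquad r_e=\frac{x_e-a_e}{a_e}.
\]
Thus $F_e'(x_e)=(-1+r_e+\xi_e)/a_e$. For a frozen arc, put $F_e(x_e)=-\ln x_e$. Logarithms occur only in the analysis.

Vectors in the update rule are indexed by live arcs. Let $A=\mathrm{diag}(a)$. A \emph{live circulation} is a circulation supported on live arcs. Let $\Pi$ be the orthogonal projection onto $\{A^{-1}\Delta:\Delta\text{ a live circulation}\}$.

Let $x^k$ be the flow after step $k$. A \emph{window of level $\ell$} is a set of steps $(i,j]$ with $2^\ell\mid i$ and $j=i+2^\ell$. The algorithm occasionally \emph{resets} an arc at the end of a step. An arc is \emph{steady} in $(i,j]$ if it is live after step $i$ and is not reset at any step $i+1,\dots,j-1$. It then has the same anchor throughout the window, and we put
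\[
\rho_e=\frac{x^j_e-x^i_e}{a_e},\qquad E_{ij}=\sum_{e\text{ steady}}\rho_e^2 .
\]
The window \emph{triggers} the steady arcs with $|\rho_e|\ge\delta$. A \emph{ramp} of length $2^\ell$ moves a residual linearly to zero over the next $2^\ell$ steps.

\begin{algorithm}[ht]
\caption{Path following on the quadratic model}\label{alg:ipm}
\begin{algorithmic}[1]
\State $x\gets x^0$, $a\gets x^0$, $\xi\gets0$, $t\gets0$; all arcs are live
\For{$k=1,2,\dots$}
\State \textbf{if} $\Pi Ac=0$ \textbf{then return} $x$
\State Choose $\Delta t>0$ with $\delta/2\le\Delta t\,\|\Pi Ac\|_2\le\delta$
\State Let $\Delta\xi$ be the change prescribed for this step by the ramps in progress
\State $x\gets x-A\Pi(\Delta t\,Ac+\Delta\xi)$, \ $t\gets t+\Delta t$, \ $\xi\gets\xi+\Delta\xi$
\For{each arc $e$ triggered by a window ending at $k$} \Comment{reset $e$}
\If{$x_e\le\theta$ and $e$ is not a bridge of the live graph}
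\State Freeze $e$
\Else
\State Set $a_e$ to the largest $2^p(1+q\delta)\le x_e$ with $p,q\in\mathbb Z$ and $0\le q<1/\delta$
\State Set $\xi_e$ so that $F_e'(x_e)$ keeps its value
\State Let $\ell$ be the largest level of a window triggering $e$ now
\State Replace any ramp of $e$ by a new ramp of length $2^\ell$
\EndIf
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

The live arcs always form a connected spanning subgraph. We analyze the first $K<2^L$ steps, so that all windows have level less than $L$. Lemma~\ref{lem:count} will show that the algorithm stops within this range.

\begin{lemma}[Invariants]\label{lem:inv}
The vector $x$ is a positive flow meeting the demands, and the following hold.
\begin{enumerate}
\item The vector $tc+F'(x)$ is orthogonal to every live circulation.
\item Each step $\Delta x$ satisfies $\delta/4\le\|A^{-1}\Delta x\|_2\le2\delta$ and $c^\top\Delta x<0$.
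\item Every live arc has $|r_e|\le\eps$ and $|\xi_e|\le2L\eps^2$, both before and after the resets.
\end{enumerate}
\end{lemma}

\begin{proof}
Each step adds a live circulation. Item 1 holds initially by the choice of $x^0$. A step changes $tc+F'(x)$ by $A^{-1}(I-\Pi)(\Delta t\,Ac+\Delta\xi)$, which is orthogonal to live circulations. Changing an anchor preserves $F'_e(x_e)$, and freezing shrinks the space of live circulations. So item 1 persists. We prove items 2 and 3 at step $k$, assuming them for earlier steps.

An earlier window of level $\ell$ has $E_{ij}\le(2^\ell\cdot2\delta)^2$, so it triggered at most $4^{\ell+1}$ arcs. All ramps of length $2^\ell$ now in progress come from a single window, and each changes its residual by at most $2L\eps^2/2^\ell$ per step. Summing squares over the levels gives
\[
\|\Delta\xi\|_2\le2\sqrt L\cdot2L\eps^2\le\delta/4 .
\]
Since $A^{-1}\Delta x=-\Delta t\,\Pi Ac-\Pi\Delta\xi$, the norm bounds in item 2 follow. Moreover,
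\[
c^\top\Delta x=-\Delta t\,\|\Pi Ac\|_2^2-(\Pi Ac)^\top\Delta\xi\le-\|\Pi Ac\|_2\,(\delta/2-\delta/4)<0 .
\]

Let $k_0<k$ be the last step at which a live arc $e$ was reset, or $0$ if there is none. Just after that step, $|r_e|\le\delta$. The steps $(k_0,k-1]$ split into at most $2L$ windows. The arc is steady in each and was triggered by none. Including step $k$, we get $|r_e|\le\delta+2L\delta+2\delta\le\eps$. In particular $x_e>0$.

A change of anchor preserves the quantity
\begin{equation}\label{eq:defect}
u_e:=1+x_eF_e'(x_e)=r_e^2+(1+r_e)\xi_e .
\end{equation}
So the new residual has absolute value at most $((1+\eps)|\xi_e|+\eps^2)/(1-\eps)$. A ramp of length $2^\ell$ starts at a multiple of $2^\ell$. If it is interrupted before reaching zero, the interrupting window has level less than $\ell$. Hence at most $L$ resets have occurred since $\xi_e$ was last zero, and
\[
|\xi_e|\le L\eps^2\Big(\frac{1+\eps}{1-\eps}\Big)^L\le2L\eps^2 .\qedhere
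\]
\end{proof}

Put $\lambda=3L\eps^3$. Lemma~\ref{lem:inv}, equation \eqref{eq:defect} and Taylor's theorem give, for every live arc,
\begin{equation}\label{eq:close}
|u_e|\le3L\eps^2,\qquad u_e^2\le\lambda,\qquad|F_e(x_e)+\ln x_e|\le\lambda .
\end{equation}
An arc reset with $x_e\le\theta$ is frozen or is a bridge, and in either case its flow never changes again. Thus $\theta/2\le x_e\le O(mU)$ always, and $|\ln x_e|\le L$.

\begin{lemma}[Correctness]\label{lem:correct}
If Algorithm~\ref{alg:ipm} returns $x$, then $\|x-f'\|_\infty\le1/10$ for some optimal flow $f'$.
\end{lemma}

\begin{proof}
Fix an integral optimal flow $f$. We show by induction that $f$ vanishes on frozen arcs. Assume this holds now, and decompose $f-x$ conformally into cycles. A cycle through a frozen arc traverses it backward, so such cycles have total weight at most $m\theta$. Let $\Delta$ be the sum of the other cycles. It is a live circulation, and $\|x+\Delta-f\|_\infty\le m\theta$. Both $x+\Delta$ and $f-\Delta$ are nonnegative, so the optimality of $f$ gives $c^\top\Delta\le0$.

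On live arcs, put $s_e=-F'_e(x_e)=(1-u_e)/x_e$, which lies in $[1/(2x_e),2/x_e]$. Lemma~\ref{lem:inv} gives $s^\top\Delta=t\,c^\top\Delta\le0$. Therefore
\[
\sum_{e\text{ live}}s_e(x_e+\Delta_e)\le\sum_{e\text{ live}}s_ex_e\le2m,
\]
and so $x_e+\Delta_e\le4mx_e$. If $x_e\le\theta$, then $f_e\le5m\theta<1$, that is, $f_e=0$. This completes the induction.

At termination every live circulation has cost zero. Then $f'=f-\Delta$ is optimal, and $\|x-f'\|_\infty\le m\theta=1/10$.
\end{proof}

\subsection{Bounding the total movement}

Let $N$ be the number of resets in the first $K$ steps. Let $\cE$ be the sum of $E_{ij}$ over all windows completed in these steps.

\begin{lemma}\label{lem:count}
We have $\cE=O(mL^2)$ and $N,K=O(mL^{12})$. In particular, the algorithm stops before step $2^L$.
\end{lemma}

\begin{proof}
Let $F^i_e$ be the model of arc $e$ after the resets of step $i$, let $t_i$ be the parameter at that time, and put $\Psi_i=\sum_eF^i_e(x^i_e)$. By \eqref{eq:close}, $|\Psi_i|=O(mL)$.

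Fix a window $(i,j]$ and let $\Delta=x^j-x^i$. This is a circulation on the arcs that are live after step $i$. Items 1 and 2 of Lemma~\ref{lem:inv} give $\sum_e(F^i_e)'(x^i_e)\Delta_e=-t_i\,c^\top\Delta\ge0$. Hence
\[
\Psi_j-\Psi_i\ge\sum_eD_e,\qquad D_e:=F^j_e(x^j_e)-F^i_e(x^i_e)-(F^i_e)'(x^i_e)\Delta_e .
\]
We bound $D_e$ in three cases.
\begin{itemize}
\item If $e$ is already frozen after step $i$, then $D_e=0$.
\item Suppose $e$ is steady. Before a possible reset at step $j$, its model has changed only through its residual, by some amount $\chi_e$. The model is quadratic, so at that moment the expression defining $D_e$ equals $\frac12\rho_e^2+\chi_er_e\ge\frac12\rho_e^2-\eps|\chi_e|$. By \eqref{eq:close}, a reset at step $j$ lowers it by at most $2\lambda$.
\item Otherwise $e$ is reset strictly inside the window. Let $q=x^j_e/x^i_e$, and let $u$ be the value of $u_e$ after step $i$. By \eqref{eq:close}, and by minimizing over $q>0$,
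\[
D_e\ge-\ln q+(1-u)(q-1)-2\lambda\ge\ln(1-u)+u-2\lambda\ge-u^2-2\lambda\ge-3\lambda .
\]
\end{itemize}

Now sum over the windows of one level. The differences $\Psi_j-\Psi_i$ telescope to $O(mL)$. Each reset lies in at most one of these windows. Each ramp changes a residual by at most $2L\eps^2$ in total, so the terms $\eps|\chi_e|$ add up to at most $\lambda N$. Thus the sum of $\frac12E_{ij}$ over the level is at most $O(mL)+4\lambda N$. Summing over the $L$ levels,
\[
\cE\le O(mL^2)+8L\lambda N\le O(mL^2)+\tfrac12\delta^2N,
\]
because $8L\lambda=1536L^5\delta^3\le\delta^2/2$.

Every reset contributes its own term $\rho_e^2\ge\delta^2$ to $\cE$, so $\delta^2N\le\cE$. Hence $\cE=O(mL^2)$ and $N=O(mL^2/\delta^2)$. In a window of level $0$ every live arc is steady, so each step contributes at least $\delta^2/16$ to $\cE$. This gives $K=O(mL^2/\delta^2)$. The hidden constants do not depend on $C$, so for large $C$ we have $K<2^L-1$.
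\end{proof}

\section{Nested dissection on bounded treewidth graphs}\label{sec:nd}

\subsection{Separator tree}

\begin{definition}
A \emph{separator tree} $\cT$ of a connected graph is a rooted binary tree whose leaves are the arcs. We identify a node $H$ with the subgraph formed by the arcs below it. Its \emph{boundary} $\partial H$ consists of the vertices incident to an arc in $H$ and an arc outside $H$. For a leaf, $W_H$ is the set of endpoints of its arc. For a node with children $H_1,H_2$, put $W_H=\partial H_1\cup\partial H_2$. The \emph{eliminated vertices} are $I_H=W_H\setminus\partial H$. We write $\eta$ for the height of $\cT$ and $w=\max_H|W_H|$.
\end{definition}

Note that $\partial H\subseteq W_H$. Each vertex $v$ is eliminated at exactly one node $H(v)$, namely the lowest node containing all arcs at $v$. Recursive splitting at balanced bags gives the following.

\begin{lemma}[{\cite{DLY}, \cite[Section 4.1]{DY}}]\label{lem:tree}
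Given a tree decomposition of width $\tau$ and size $S$ of a graph with $m$ arcs, a separator tree with $\eta=O(\log m)$ and $w=\Ot(\tau)$ can be built deterministically in $\Ot(m\tau+S)$ time.
\end{lemma}

The leaves in~\cite{DY} hold $O(\tau)$ arcs. Halving them repeatedly gives the form above.

\subsection{Distance labels}\label{sec:labels}

Let $G$ be strongly connected, with real costs and a separator tree $\cT$. For a forest $R$ of arcs, let $G_R$ be $G$ together with a reverse copy, of cost $-c_e$, of every $e\in R$. The copy is placed in the same leaf as $e$. We call the components of $R$, including isolated vertices, \emph{clusters}. Assume that $G_R$ has no negative cycle, and let $\dist_H$ denote distance in $G_R$ using only the arcs of $H$.

At every node $H$ we store the table of $\dist_H$ on $W_H\times W_H$. A path in $H$ can pass from one child to the other only at a vertex of both boundaries. So the table consists of the distances in an auxiliary graph on $W_H$, which has an arc $(p,q)$ of length $\dist_{H_i}(p,q)$ for each child $H_i$ and all $p,q\in\partial H_i$. The Floyd--Warshall algorithm computes all tables in $O(mw^3)$ operations, and detects a negative cycle if there is one. Adding an arc to $R$ changes the tables on one leaf-to-root path and costs $\Ot(w^3)$.

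For a set $T$ of terminals, the \emph{label graph} has the following \emph{virtual arcs}. For every $u\in T$, every ancestor $H$ of $H(u)$ (including $H(u)$ itself), and every $z\in W_H\setminus\{u\}$, it has an arc $(u,z)$ of cost $\dist_H(u,z)$ and an arc $(z,u)$ of cost $\dist_H(z,u)$. Arcs of infinite cost are omitted.

\begin{lemma}\label{lem:labels}
The label graph is connected and has at most $2|T|w(\eta+1)$ arcs. Each arc represents a walk of the same cost in $G_R$, and distances between terminals are the same as in $G_R$. The label graph, with a tree decomposition of width $\Ot(w)$ and size $\Ot(|T|w)$, can be built in $\Ot(|T|w^2)$ operations.
\end{lemma}

\begin{proof}
If $H'$ is the child of $H$ on the way to $H(u)$, then $H'$ contains all arcs at $u$, and
\begin{equation}\label{eq:label}
\dist_H(u,z)=\min_{p\in\partial H'}\big(\dist_{H'}(u,p)+\dist_H(p,z)\big)\qquad(z\in W_H).
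\end{equation}
Together with the symmetric formula, this computes the arcs at $u$ in $\Ot(w^2)$ operations. Every terminal is joined to all other vertices of $W_{\mathrm{root}}$, so the label graph is connected.

Take a shortest path between terminals $u$ and $v$, and choose a vertex $z$ on it for which $H=H(z)$ has minimum depth. The nodes of two adjacent vertices are both ancestors of the leaf of their arc, so they are comparable. Moving along the path, we see that every vertex on it is eliminated in the subtree of $H$. The path therefore lies in $H$, and its cost is $\dist_H(u,z)+\dist_H(z,v)$. So the label graph preserves this distance.

For the decomposition, keep the ancestors of the nodes $H(u)$, $u\in T$. The bag of a node is the union of the sets $W_H$ over its ancestors, restricted to the label graph. The bags containing a vertex $z$ are those at or below $H(z)$, and the arcs created for $u$ lie in the bag of $H(u)$.
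\end{proof}

The walk behind a virtual arc can be long. The next lemma lets us contract it at a cost proportional to the number of clusters merged. Call a virtual arc \emph{tight} for a potential if its cost equals the potential difference of its ends.

\begin{lemma}\label{lem:join}
Given a set $Q$ of virtual arcs, we can extend $R$ to a forest $R'$ in which the ends of each arc of $Q$ lie in one cluster, using $\Ot(|Q|+|R'\setminus R|\,w^3)$ operations. If $y$ is feasible in $G_R$ and all arcs of $Q$ are tight for $y$, then so are all arcs of $R'\setminus R$.
\end{lemma}

\begin{proof}
We keep the clusters in a union--find structure, and use the tables of $G_R$ throughout. For $p,q\in W_H$ with $\dist_H(p,q)<\infty$, define $\textsc{Join}(H,p,q)$ as follows. If $p$ and $q$ are currently in one cluster, return. If $H$ is a leaf, add its arc to the forest. Otherwise find a simple shortest path from $p$ to $q$ in the auxiliary graph of $H$, in $O(w^3)$ operations, and call \textsc{Join} on the appropriate child for each of its arcs.

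The minimizers in \eqref{eq:label} split a virtual arc into at most $\eta+1$ shortest paths between vertices of sets $W_H$. Call \textsc{Join} on each of them. A call that does not return at once ends with $p$ and $q$ in one cluster, so it encloses an addition to the forest. Each addition is enclosed in at most $\eta+1$ calls. This proves the time bound.

Every added arc lies on a walk whose ends and cost are those of an arc of $Q$. If that virtual arc is tight, the nonnegative slacks along the walk sum to zero, so each is zero.
\end{proof}

\section{Solution maintenance}

We now implement Algorithm~\ref{alg:ipm}, using a separator tree for the instance of Section~\ref{sec:ipm}. In this section $\Ot(\cdot)$ also hides powers of $\log U$.

\paragraph{Implicit representation.}
By item 1 of Lemma~\ref{lem:inv}, there are potentials $y$ with $tc_e+F_e'(x_e)=(\nabla y)_e$ on live arcs. Between modifications of an arc, its residual is an affine function of the step number $k$. Solving for $x_e$ gives
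\[
x_e=\gamma_e+a_e^2\Lambda_e,\qquad\Lambda_e=(\nabla y)_e-tc_e-k\nu_e,
\]
where $\xi_e=\xi_e^\circ+k\,a_e\nu_e$ and $\gamma_e=a_e(2-\xi^\circ_e)$. For a frozen arc we use the same formula with $a_e=0$ and $\gamma_e=x_e$. The coefficients of an arc are \emph{modified} only when it is reset or its ramp ends. By Lemma~\ref{lem:count} there are at most $2N=\Ot(m)$ modifications.

Flow conservation says exactly that $y$ minimizes $\sum_eJ_e$, where
\[
J_e(y,t,k)=\tfrac12a_e^2\Lambda_e^2+(\gamma_e-x^0_e)(\nabla y)_e .
\]
Fix the potential of one vertex of $I_{\mathrm{root}}$ at zero. Since the live graph is connected, the minimizer is then unique.

For a node $H$, let $J_H(y_{\partial H},t,k)$ be the minimum of $\sum_{e\in H}J_e$ over the potentials of the non-boundary vertices of $H$. We store a quadratic function as a symmetric matrix, with an extra index for the constant $1$. At $H$ we store three matrices of order $O(w)$:
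\begin{itemize}
\item the matrix of $J_{H_1}+J_{H_2}$, or of $J_e$ at a leaf;
\item the inverse of its block indexed by $I_H$ (omitting the fixed vertex at the root), which is positive definite because the live graph is connected;
\item the Schur complement obtained by eliminating that block, which is the matrix of $J_H$.
\end{itemize}
Initialization takes $\sum_HO((1+|I_H|)w^2)=O(mw^2)$ operations. Given $(y_{\partial H},t,k)$, we recover $y$ on $W_H$ in $O(w^2)$ operations. So potentials and flows can be evaluated from the root downward.

\paragraph{Modifications.}
A modification changes the matrix of one leaf by $ZYZ^\top$, where $Y$ is symmetric of order $O(1)$. Suppose the matrix $\left(\begin{smallmatrix}P&B\\B^\top&D\end{smallmatrix}\right)$ of a node changes in this way, where $P$ is the eliminated block and $Z$ has blocks $Z_1,Z_2$. Put
\[
Y'=Y(I+Z_1^\top P^{-1}Z_1Y)^{-1},\qquad Z'=Z_2-B^\top P^{-1}Z_1 .
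\]
The inverse exists because the eliminated block is invertible before and after the change. By the Woodbury identity, $P^{-1}$ changes by $-P^{-1}Z_1Y'Z_1^\top P^{-1}$, and the Schur complement changes by $Z'Y'Z'^\top$. The change passed to the parent thus has the same form and the same inner dimension. A modification therefore costs $\Ot(w^2)$.

We copy the nodes on the modified path rather than overwrite them, so every earlier version of the tree stays available. Bridges are tested with the deterministic connectivity structure of~\cite{HLT}. A new anchor is found by binary search.

\paragraph{Energies.}
Let $\mathsf Q_H$ be twice the homogeneous quadratic part of $J_H$. Consider two states in which the arcs of $H$ have the same coefficients. The difference of their potentials minimizes the homogeneous part of $\sum_{e\in H}J_e$, given the differences on $\partial H$, in $t$ and in $k$. Hence
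\begin{equation}\label{eq:energy}
\mathsf Q_H(\Delta y_{\partial H},\Delta t,\Delta k)=\sum_{e\in H}a_e^2(\Delta\Lambda_e)^2=\sum_{e\in H\text{ live}}(\Delta x_e/a_e)^2 .
\end{equation}
We call this the \emph{energy} of $H$. It is evaluated in $O(w^2)$ operations.

\begin{proof}[Proof of Theorem~\ref{thm:ipm}]
Correctness is Lemma~\ref{lem:correct}. It remains to choose the step lengths, find the triggered arcs, and bound the encoding lengths.

\emph{Step lengths.} For $(\Delta t,\Delta k)=(1,0)$, the energy of the root is
\[
\Sigma=\min_y\|A(c-\nabla y)\|_2^2=\|\Pi Ac\|_2^2 .
\]
This gives the stopping test. If $\Sigma>0$, descend from the root, always entering the child of larger energy. At the leaf $e$ that we reach, the number $g=a_e|c_e-(\nabla y)_e|$ satisfies $2^{-\eta}\Sigma\le g^2\le\Sigma$. Start with $\Delta t=\delta/g$ and halve it until $(\Delta t)^2\Sigma\le\delta^2$. This finds a valid $\Delta t$ in $\Ot(w^2)$ operations, without square roots. The step itself only changes $t$ and $k$.

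\emph{Triggered arcs.} When a window $(i,j]$ ends, we compare two states: the version stored after step $i$, evaluated at $(t_i,i)$, and the current version, evaluated at $(t_j,j)$. All windows ending at $j$ are examined before the modifications of step $j$. Call a node \emph{touched} if a leaf below it was modified at one of the steps $i+1,\dots,j-1$.

Traverse both versions from the root, computing the potentials in each. Expand a node if it is touched, or if it is untouched and has energy at least $\delta^2$. At a leaf, test the arc directly. By \eqref{eq:energy}, every triggered arc is found.

All live arcs of an untouched node are steady. Nodes of equal depth have disjoint arc sets, so at most $(\eta+1)E_{ij}/\delta^2$ untouched nodes are expanded. Each modification touches $\eta+1$ nodes in at most one window per level. There are at most $2K$ windows. The total number of visited nodes is therefore
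\[
O\big(K+(\eta+1)(LN+\cE/\delta^2)\big)=\Ot(m)
\]
by Lemma~\ref{lem:count}. Each visit costs $O(w^2)$. Adding the cost of Lemma~\ref{lem:tree}, the modifications, and one final traversal to output $x$, we obtain $\Ot(m\tau^2+S)$ operations.

\emph{Encoding lengths.} Suppose the costs are rational. Every anchor has $O(L)$ bits. The matrix $\Pi$ and the number $\Delta t$ depend only on the current anchors, the live arcs and the costs. Their lengths are thus polynomially bounded, regardless of the earlier steps. Each step or reset changes the vector of flows, residuals, ramp slopes and $t$ by an affine map whose coefficients have polynomial length. A composition of polynomially many such maps has polynomial length. Every stored matrix entry is a ratio of determinants in these data, so it has polynomial length too.
\end{proof}

\section{Proof of main theorems}

We need one standard proximity bound.

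\begin{lemma}\label{lem:prox}
Let $g$ be optimal for demands $\hat b$ in a transshipment instance, and let $b'$ be feasible demands. Then some optimal flow $g'$ for $b'$ satisfies $\|g'-g\|_\infty\le\|b'-\hat b\|_1$.
\end{lemma}

\begin{proof}
Take an optimal flow $g''$ for $b'$ and decompose $g''-g$ conformally. Let $z$ be the sum of the cycles. Since $g+z\ge0$, we have $c^\top z\ge0$. So $g'=g''-z\ge0$ is optimal for $b'$. It differs from $g$ by paths of total weight at most $\|b'-\hat b\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Preprocessing.} Loops are handled separately. Subdivide all arcs of finite capacity. Add a vertex $o$ joined in both directions to every other vertex, by arcs of cost $1+\sum_e|c_e|$. This creates no new negative cycle. If the original instance is feasible, then optimal flows avoid $o$, by the cycle argument of Section~\ref{sec:ipm}.

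We now have a strongly connected transshipment instance $G$ with demands $d$. It has $n=O(m)$ vertices, $O(m)$ arcs and width $O(\tau)$. Build its separator tree and distance tables. If they reveal a negative cycle, the original instance is infeasible or unbounded, and a run with zero original costs decides which. So assume that there is no negative cycle.

\emph{The invariant.} We grow a forest $R$, starting from $R=\emptyset$, such that $G_R$ and $G$ have the same optimal value for $d$. We regard a flow in $G_R$ as a vector on the arcs of $G$ that may be negative on $R$. Each cluster has a representative, which holds the cluster's total demand. Call the resulting demand vector $b$. Every feasible potential of $G_R$ is tight on $R$. Hence $b$ and $d$ have the same optimal potentials in $G_R$.

\emph{A round.} Put $\Gamma=20n^2w(\eta+1)$. While $\beta:=\|b\|_1>0$, do the following.
\begin{enumerate}
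\item Set $\sigma=\beta/\Gamma^2$. The terminals $T$ are the representatives with $|b_v|\ge\sigma$. This set is nonempty, and we find it using a heap.
\item Round $b_v/\sigma$ to an integer at each terminal by binary search, and use zero elsewhere. Adjust one terminal so that the sum is zero. The resulting vector $\hat b$ has $\|\hat b-b/\sigma\|_1\le2n$ and $\|\hat b\|_1=m^{O(1)}$.
\item Apply Theorem~\ref{thm:ipm} to the label graph of $T$ with demands $\hat b$. This gives a vector $x$ within $1/10$ of an optimal flow $g$.
\item Let $Q$ be the set of virtual arcs with $x_e\ge3n$. Extend $R$ by Lemma~\ref{lem:join}, and update the tables and representatives.
\end{enumerate}

We check the invariant. Let $G^+$ be $G_R$ together with the virtual arcs. Since these represent walks, $G^+$ and $G_R$ have the same feasible potentials. The label graph preserves distances between terminals, and an optimal flow decomposes into shortest paths between terminals and cycles of cost zero. So $g$ is optimal for $\hat b$ in $G^+$.

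Every arc of $Q$ has $g_e>2n$. By Lemma~\ref{lem:prox}, it carries positive flow in an optimal solution for $b/\sigma$ in $G^+$. It is therefore tight for every optimal potential $y$ of $G_R$. By Lemma~\ref{lem:join}, the arcs added to $R$ are tight for $y$ as well. Thus $y$ stays feasible after their reverse copies are added, and the optimal value is unchanged.

\emph{The total number of terminals.} After a round, every virtual arc between different clusters lies outside $Q$ and has $g_e\le4n$. There are at most $2nw(\eta+1)$ virtual arcs. Summing flow conservation over each new cluster, we see that the new value $\beta'$ satisfies
\[
\beta'/\sigma\le2n+2\cdot4n\cdot2nw(\eta+1)\le\Gamma .
\]
So $\beta'\le\beta/\Gamma$. Suppose the representative $v$ of a cluster is a terminal in some round. Three rounds later, $\|b\|_1$ is at most $\beta/\Gamma^3<\sigma\le|b_v|$, so the cluster has been merged by then. Each cluster thus supplies a terminal in at most three rounds. Fewer than $2n$ clusters ever exist, so $\sum|T|\le6n$ over all rounds.

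By Lemma~\ref{lem:labels} and Theorem~\ref{thm:ipm}, steps 1--3 of a round take $\Ot(|T|w\cdot w^2)$ operations. Step 4 takes $\Ot(|T|w)$, plus $\Ot(w^3)$ for each of the fewer than $n$ arcs ever added to $R$. The total is $\Ot(m\tau^3)$.

\emph{Optimal potentials.} At the end every cluster has demand zero, so there is a flow $f^R$ supported on $R$ that meets $d$ in $G_R$. Let $y_v$ be the distance from $o$ to $v$ in $G_R$. By the proof of Lemma~\ref{lem:labels}, it is obtained from the labels of $o$ and $v$ in $\Ot(w^2)$ operations. The potential $y$ is feasible in $G_R$ and tight on $R$, so both $y$ and $f^R$ are optimal in $G_R$. By the invariant, $y$ is optimal in $G$.

\emph{An optimal flow.} The flow $f^R$ may be negative on some arcs, so we run the procedure once more with new costs. Number the arcs of $G$ so that those tight for $y$ come first, and give the $i$-th arc cost $2^i$. The signed cost of any undirected simple cycle is then nonzero, and its sign is that of its highest-numbered arc. This has two consequences.

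First, an optimal flow for the new costs uses only tight arcs. Indeed, some feasible flow uses only tight arcs. If an optimal flow used another arc, a conformal cycle leading toward that feasible flow would decrease every non-tight arc on it, and would have negative cost.

Second, the optimal flow in every $G_R$ is unique, since two optimal flows differ by cycles of cost zero. By the invariant, the optimal flow of $G$ is also optimal in $G_R$, so it equals the final flow $f^R$ of the second run. This flow is nonnegative and supported on arcs tight for $y$. It is therefore optimal for the original costs. The input is feasible exactly when this flow avoids $o$.

\emph{Encoding lengths.} Distances are signed sums of costs, and cluster demands are sums of entries of $d$. The costs $2^i$ have $O(m)$ bits and are computed by doubling. The output of Theorem~\ref{thm:ipm} is used only in comparisons, so lengths do not accumulate from round to round. All numbers have polynomial length.
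\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By~\cite[Corollary 1.2]{DY}, a tree decomposition of width $O(\tw(G)\log m)$ can be found in $\Ot(m\cdot\tw(G)^3)$ expected time. By~\cite{FLSPW}, one of width $O(\tw(G)^2)$ can be found deterministically in $\Ot(m\cdot\tw(G)^7)$ time. Apply Theorem~\ref{thm:main} to either decomposition.
\end{proof}

\end{document}
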